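\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\s}{\mathsf{s}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\EY}{\mathscr{E}^{\mathsf{Y}}}
\newcommand{\DY}{\mathscr{D}^{\mathsf{Y}}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\mug}{\mu_{\mathrm{Gin}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Coulomb interacting Brownian motions are diffusive]{Ginibre and Coulomb interacting Brownian motions in infinite dimensions are diffusive}
\author{Claude}
\date{Autonomous unpublished manuscript}

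\begin{abstract}
We prove that the tagged particles of the Ginibre interacting Brownian motion are diffusive. For almost every initial configuration, each particle converges under diffusive scaling to $\sigma B$, where $B$ is a planar Brownian motion and $1/2\le\sigma^2<7/8$. This refutes the sub-diffusivity asserted by Osada. More generally, the self-diffusion matrix of every translation invariant Coulomb random point field with locally bounded correlation functions is positive definite, in all dimensions $d\ge2$ and at all inverse temperatures $\beta>0$. A conjecture of H.~Osada and S.~Osada is therefore false for $d=2$ and true for $d\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:1}

Let $d\ge2$. The Coulomb potential on $\Rd$ is $\Psi(x)=-\log|x|$ for $d=2$ and $\Psi(x)=|x|^{2-d}/(d-2)$ for $d\ge3$. It satisfies $-\Delta\Psi=c_d\delta_0$ with $c_d>0$. Infinitely many Brownian particles $\mathbf X=(X^i)_{i\in\mathbb N}$ that repel one another through $\Psi$ at inverse temperature $\beta>0$ obey the infinite-dimensional stochastic differential equation (ISDE)
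\begin{equation}\label{isde}
X^i_t-X^i_0=B^i_t+\frac\beta2\int_0^t\lim_{R\to\infty}\sum_{j\ne i,\ |X^i_u-X^j_u|<R}\frac{X^i_u-X^j_u}{|X^i_u-X^j_u|^d}\,du,
\end{equation}
where the $B^i$ are independent standard Brownian motions \cite{o.isde,OO}. Forgetting the labels gives the process $\mathsf X_t=\sum_i\delta_{X^i_t}$. We study the situation in which $\mathsf X$ is reversible with respect to a translation invariant random point field $\mu$.

Our subject is the long-time motion of a single particle. The theory of Kipnis and Varadhan \cite{KV,De,o.inv2} shows that $\epsilon X^i_{t/\epsilon^2}$ converges to a Brownian motion. Its covariance, averaged over the environment of the particle, is written $2\alpha$, and $\alpha$ is called the self-diffusion matrix. That theory leaves open whether $\alpha$ is degenerate.

For short-range interactions in $d\ge2$, positivity is known for exclusion processes \cite{KV,Spohn} and for Ruelle-class potentials with a hard core \cite{o.p}. For $d=1$, non-collision forces $\alpha=0$ \cite{o.nc}. For the Coulomb potential with $d=\beta=2$, Osada \cite[Theorem 1.1]{o.sub} asserted that $\alpha=0$. H.~Osada and S.~Osada \cite{OO} then conjectured that, at every $\beta>0$, the self-diffusion matrix of \eqref{isde} vanishes for $d=2$ and is positive for $d\ge3$. We prove positivity in all of these cases.

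The case $d=\beta=2$ is the Ginibre interacting Brownian motion. Its equilibrium state $\mug$ is the determinantal random point field on $\mathbb R^2\cong\mathbb C$ with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$. Fix a label $\mathfrak l$, that is, a measurable enumeration of the points of a configuration. For $\mug\circ\mathfrak l^{-1}$-a.s.\ $\mathbf s$, let $P_{\mathbf s}$ be the law of the solution of \eqref{isde} starting at $\mathbf s$ that is constructed in \cite{o.isde,OT}. This is the process studied in \cite{o.sub}.

\begin{theorem}\label{t:gin}
Let $d=\beta=2$. There is a constant $\sigma>0$ with
\[
\tfrac12\le\sigma^2\le\tfrac{405}{469}<\tfrac78
\]
such that the following hold.

\noindent\textup{(1)} For $\mug\circ\mathfrak l^{-1}$-a.s.\ $\mathbf s$ and each $i\in\mathbb N$, under $P_{\mathbf s}$,
\[
\lim_{\epsilon\to0}\epsilon X^i_{\cdot/\epsilon^2}=\sigma B\quad\text{weakly in }C([0,\infty);\mathbb R^2),
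\]
and $\limsup_{t\to\infty}|X^i_t|/\sqrt{2t\log\log t}=\sigma$ almost surely.

\noindent\textup{(2)} Let a particle $X$ start at the origin, and let the others start from the reduced Palm measure. Then, for all $t\ge0$,
\[
2\sigma^2t\le E|X_t|^2\le2\sigma^2t+2(1-\sigma^2)\min\{t,1\}.
\]
In particular, $t\le E|X_t|^2\le2t$.
\end{theorem}

\begin{remark}
Theorem \ref{t:gin} shows that \cite[Theorem 1.1]{o.sub} is incorrect. Our proofs do not depend on locating the gap, but we believe that it lies in the proof of \cite[Lemma 6.1]{o.sub}. The test function there has the form $\chi(\s)=\int\Xi(\y)\,\mu_0(d\y\,|\,\mathcal G_\infty)(\s)$, where $\mu_0$ is the reduced Palm measure at the origin. Translating $\s$ moves both the integrand and the base point of the Palm measure. The difference quotient computed there retains only the first effect. If $\mathcal G_\infty$ is trivial, for example, then $\chi$ is constant and the two effects cancel.
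\end{remark}

The field $\mug$ is very rigid \cite{GP,OS}, but this rigidity concerns the unlabeled configuration. Two neighboring particles can trade places without changing that configuration. We shall see that such exchanges make the particles diffusive in every Coulomb system.

We now describe the general setting. Let $S_r(a)=\{x\in\Rd;|x-a|<r\}$ and $S_r=S_r(0)$. Let $\mathsf S$ be the space of locally finite configurations $\s=\sum_i\delta_{s_i}$ on $\Rd$, with the vague topology. We write $x\in\s$ if $x$ is one of the $s_i$. Let $\vartheta_a\s=\sum_i\delta_{s_i-a}$, and let $\pi_R\s$ and $\pi_R^c\s$ be the restrictions of $\s$ to $S_R$ and to its complement. For a probability measure $\mu$ on $\mathsf S$, we assume the following.

\smallskip
\noindent\textbf{(A1)} $\mu$ is translation invariant, and $\s(\Rd)=\infty$ for $\mu$-a.s.\ $\s$.

\noindent\textbf{(A2)} The correlation functions of $\mu$ of all orders are locally bounded.

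\begin{definition}\label{d:C}
Let $\beta,\kappa>0$. We call $\mu$ a Coulomb random point field if, for each $R\in\mathbb N$, conditionally on $\pi_R^c\s$ and $m=\s(S_R)$, the points in $S_R$ have a density proportional to
\begin{equation}\label{dlr}
\exp\Big\{-\beta\sum_{i<j}\Psi(x_i-x_j)-\beta\sum_{i=1}^mV(x_i)\Big\}.
\end{equation}
Here $V$ depends measurably on $(\pi_R^c\s,m)$ and satisfies $\Delta V=2d\kappa$ in $S_R$.
\end{definition}

These are the canonical Dobrushin--Lanford--Ruelle equations, and $2d\kappa/c_d$ is the density of the background charge. No estimate on $V$ is assumed.

\smallskip
\noindent\textbf{(A3)} $\mu$ is a Coulomb random point field.
\smallskip

For $d=2$, these equations were proved for $\mug$ in \cite{BQ}, and for the limits of the one-component plasma at every $\beta$ in \cite{Leble}. The next proposition covers every dimension.

\begin{proposition}\label{p:lim}
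Let $\s_N$ be the $N$-particle gas on $\Rd$ whose density is proportional to \eqref{dlr} with $m=N$ and $V=\Phi^N$. Suppose that $\Delta\Phi^N\to2d\kappa$ locally uniformly. The potential $\Phi^N$ may be random if this convergence is uniform in the randomness. If $\s_N$ converges in law along a subsequence to a field $\mu$ satisfying \textup{(A1)} and \textup{(A2)}, then $\mu$ satisfies \textup{(A3)}.
\end{proposition}

\begin{example}
Take $\Phi^N(x)=\kappa|x-a_N|^2$ with $a_N$ uniform in $S_{r_N}$, where $r_N\to\infty$ and $r_N=o(N^{1/d})$. Limit points exist and satisfy (A1) and (A2), by the local laws of \cite{AS} and the correlation bounds of \cite{Thoma1}. So (A1)--(A3) can be met for all $d\ge2$ and $\beta>0$.
\end{example}

Let $\mathscr D_\circ$ be the set of real smooth local functions on $\mathsf S$. Thus $f\in\mathscr D_\circ$ is $\sigma[\pi_R]$-measurable for some $R$ and is a smooth function of any finite number of the points. Let $\nabla_if$ be its gradient in $s_i$, and put $Df=\sum_i\nabla_if$. The closure of the form $\frac12\int\sum_i|\nabla_if|^2d\mu$ defines a $\mu$-reversible diffusion $(P_\s,\mathsf X)$, whose particles neither collide nor explode (Section \ref{s:2}). A label therefore turns it into a labeled process $\mathbf X$. This is the Coulomb interacting Brownian motion. We refer to \cite{o.isde,OT,OO} for the fact that it solves the ISDE, and we use only the Dirichlet form.

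Let $\rho$ be the intensity of $\mu$ and $\mu_0$ its reduced Palm measure, so that
\begin{equation}\label{palm}
\int\sum_{x\in\s}G\big(x,\vartheta_x(\s-\delta_x)\big)\,\mu(d\s)=\rho\iint G(x,\y)\,dx\,\mu_0(d\y).
\end{equation}
The self-diffusion matrix is given by the variational formula \cite{o.inv2}
\begin{equation}\label{var}
2(\alpha\xi,\xi)=\inf_{f\in\DY_\circ}\Q_\xi(f),\qquad
\Q_\xi(f)=\int\Big\{|\xi-Df|^2+\sum_i|\nabla_if|^2\Big\}d\mu_0,
\end{equation}
where $\xi\in\Rd$ and $\DY_\circ=\{f\in\mathscr D_\circ\cap L^2(\mu_0);\Q_0(f)<\infty\}$. By smooth truncation, it is enough to consider bounded $f$.

\begin{theorem}\label{t:coul}
Let $d\ge2$ and $\beta>0$. Assume \textup{(A1)--(A3)}.

\noindent\textup{(1)} The matrix $\alpha$ is positive definite.

\noindent\textup{(2)} If $\mu$ is ergodic under translations, then, for each $i\in\mathbb N$,
\[
\lim_{\epsilon\to0}\epsilon X^i_{\cdot/\epsilon^2}=\sqrt{2\alpha}\,B\quad\text{weakly in $C([0,\infty);\Rd)$ under $P_\s$, in $\mu$-probability.}
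\]
\end{theorem}

\begin{remark}
(1) By Theorem \ref{t:coul} and Proposition \ref{p:lim}, the conjecture of \cite{OO} for translation invariant limits of Coulomb gases fails at every temperature when $d=2$ and holds at every temperature when $d\ge3$.

\noindent(2) The proofs of Theorems \ref{t:gin} and \ref{t:coul} are independent. Positivity for $\mug$ is thus proved twice.

\noindent(3) We do not determine the exact value of $\sigma$. We also do not know whether the convergence in Theorem \ref{t:coul} holds for $\mu$-a.s.\ $\s$, as it does for $\mug$.
\end{remark}

Both proofs bound \eqref{var} from below. For the Ginibre field the bound comes from the following inequalities.

\begin{theorem}\label{t:poin}
Let $\mu=\mug$. For all $f\in\DY_\circ$,
\[
\Big|\int Df\,d\mu_0\Big|^2\le2\Var_{\mu_0}(f)\le\int\sum_i|\nabla_if|^2\,d\mu_0.
\]
\end{theorem}

Hence $Df$ cannot be close to $\xi\ne0$ while $\sum_i|\nabla_if|^2$ is small. The second inequality also gives a spectral gap for the environment seen from the particle, and this yields the almost sure statements. The proof adapts the $\bar\partial$-method by which Suzuki \cite{Suzuki} found the spectral gap of the unlabeled dynamics; see also Chafa\"\i\ \cite{Chafai} for finitely many particles. For $\mug$ itself, the holomorphic projection of a centered local function vanishes in the limit. For $\mu_0$ it survives, but it consists of states with one hole, and these have negative angular momentum.

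For Theorem \ref{t:coul}, we select one particle near each of two fixed points and exchange the two along a path of controlled energy. Letting the tagged particle pass its neighbors is also the mechanism behind \cite{KV,Spohn,o.p}. The difficulty here is that the long-range potential must be controlled from \eqref{dlr} alone. We show that its increments have exponential moments of all orders. The tool is a maximum principle in the spirit of an unpublished argument of Lieb (see \cite{RNS}) and of the work of Thoma \cite{Thoma1,Thoma2}, who also estimates probabilities by moving particles.

Section \ref{s:2} recalls the environment process and the invariance principle. Section \ref{s:3} proves Theorem \ref{t:poin}. Section \ref{s:4} estimates the potential of a Coulomb random point field, and Section \ref{s:5} carries out the exchange. Section \ref{s:6} completes the proofs of Theorems \ref{t:gin} and \ref{t:coul}. The appendix, Section \ref{s:7}, proves Proposition \ref{p:lim}.

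\section{Tagged particle and environment processes}\label{s:2}

This section collects known facts. Here $\mu$ is $\mug$ or any field satisfying (A1)--(A3).

\subsection{Dirichlet forms}
The field $\mu$ is a quasi-Gibbs measure in the sense of \cite{o.rm}. For $\mug$ this is \cite[Theorem 2.3]{o.rm}. Under (A3) it holds because $V$ is a.s.\ bounded on $S_R$ (Subsection \ref{s:41}). Hence the unlabeled and one-labeled forms are closable and the diffusion $(P_\s,\mathsf X)$ exists \cite{o.rm,o.tp}. As $d\ge2$, its particles neither collide nor explode \cite[Lemma 10.2]{OT}. For $\mug$, its labeled version is the process in Theorem \ref{t:gin} \cite{o.isde,OT}.

Let $X=X^i$ be a tagged particle, and let $\Y_t=\sum_{j\ne i}\delta_{X^j_t-X^i_t}$ be its environment.

\begin{lemma}[{\cite[Theorems 2.6 and 2.7]{o.tp}}]\label{l:env}
The form $\EY(f,f)=\frac12\Q_0(f)$ on $\DY_\circ$ is closable on $L^2(\mu_0)$. Its closure $(\EY,\DY)$ is quasi-regular, and $\Y$ is the associated $\mu_0$-reversible diffusion. The pair $(X,\Y)$ is the diffusion associated with the closure on $L^2(dx\times\mu_0)$ of the form
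\[
\mathscr E^{X\Y}(u,u)=\frac12\int\Big\{|\nabla_xu-Du|^2+\sum_i|\nabla_iu|^2\Big\}dx\,d\mu_0,\quad u\in C_0^\infty(\Rd)\otimes\DY_\circ.
\]
\end{lemma}

The operators $D$ and $\nabla_i$ and the functional $\Q_\xi$ extend to $\DY$ by continuity. We always take quasi-continuous versions of elements of $\DY$. We write $E_{\mu_0}$ for the expectation when $\Y_0$ has law $\mu_0$. The Lyons--Zheng decomposition \cite[Section 5.7]{FOT} and Doob's inequality give
\begin{equation}\label{LZ}
E_{\mu_0}\sup_{0\le t\le1}|g(\Y_t)|^2<\infty\quad\text{for }g\in\DY.
\end{equation}

\subsection{Martingales and the invariance principle}

\begin{lemma}\label{l:mart}
Let $\xi\in\Rd$ and $\lambda\ge0$. Suppose that $\psi\in\DY$ satisfies
\begin{equation}\label{cell}
\EY(\psi,g)+\lambda\int\psi g\,d\mu_0=\frac12\int(\xi,Dg)\,d\mu_0\quad\text{for all }g\in\DY.
\end{equation}
Then $M_t=(\xi,X_t-X_0)+\psi(\Y_t)-\psi(\Y_0)-\lambda\int_0^t\psi(\Y_u)\,du$ is a continuous martingale for a.e.\ starting point, and
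\[
\langle M\rangle_t=\int_0^t\Big\{|\xi-D\psi|^2+\sum_i|\nabla_i\psi|^2\Big\}(\Y_u)\,du.
\]
\end{lemma}

\begin{proof}
The function $u(x,\y)=(\xi,x)+\psi(\y)$ is locally in the domain of $\mathscr E^{X\Y}$. For $\varphi\in C_0^\infty(\Rd)$ and $g\in\DY_\circ$, the identity $\int\nabla\varphi\,dx=0$ and \eqref{cell} give
\[
\mathscr E^{X\Y}(u,\varphi\otimes g)=\int\varphi\,dx\,\Big\{\EY(\psi,g)-\frac12\int(\xi,Dg)\,d\mu_0\Big\}=-\lambda\int\varphi\psi g\,dx\,d\mu_0.
\]
So the zero-energy part in the Fukushima decomposition of $u$ is $\lambda\int_0^t\psi(\Y_u)du$ \cite[Sections 5.2 and 5.5]{FOT}. The martingale part has the stated bracket, which is integrable under $E_{\mu_0}$.
\end{proof}

As $\lambda\downarrow0$, the means of these brackets tend to $t\inf\Q_\xi$, and one obtains the following standard result.

\begin{lemma}[{\cite{KV,o.inv2}, \cite[Theorem 3.7]{o.nc}}]\label{l:KV}
Suppose that every $f\in\DY$ with $\EY(f,f)=0$ is constant. Then the convergence in Theorem \ref{t:coul}\textup{(2)} holds, with the possibly degenerate matrix $\alpha$ of \eqref{var}.
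\end{lemma}

\section{A Poincar\'e inequality for the reduced Palm measure}\label{s:3}

In this section $\mu=\mug$, and we prove Theorem \ref{t:poin}. We may assume that $f$ is bounded. Choose $R$ so that $f$, $Df$ and $\sum_i|\nabla_if|^2$ are $\sigma[\pi_R]$-measurable.

\subsection{Finite-particle approximation}
Let $\mathsf g(dz)=\pi^{-1}e^{-|z|^2}dz$ and $\varphi_k(z)=z^k/\sqrt{k!}$. The measure $\mu_0$ is determinantal with kernel $\sum_{k\ge1}\varphi_k(z)\overline{\varphi_k(w)}$ with respect to $\mathsf g$ \cite{ST}. For $I=\{k_1<\dots<k_N\}\subset\{0,1,\dots\}$, put
\[
\Omega_I=(N!)^{-1/2}\det[\varphi_{k_j}(z_i)]_{i,j=1}^N.
\]
These functions are an orthonormal basis of the antisymmetric entire functions in $L^2(\mathsf g^N)$. Norms and inner products below refer to $L^2(\mathsf g^N)$.

Let $\Omega_k=\Omega_{\{0,\dots,N\}\setminus\{k\}}$ for $0\le k\le N$. Let $E^N$ and $\Var^N$ denote mean and variance under $|\Omega_0|^2\mathsf g^N$. We regard $f$ as a symmetric function on $\mathbb C^N$ and set $G=f\Omega_0$.

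\begin{lemma}\label{l:fin}
\textup{(1)} $E^Ng\to\int g\,d\mu_0$ for each $\sigma[\pi_R]$-measurable $g\in L^1(\mu_0)$.

\noindent\textup{(2)} Let $\varepsilon_N=\sum_{I\not\subset\{0,\dots,N\}}|\langle G,\Omega_I\rangle|^2$. Then $N\varepsilon_N\to0$.
\end{lemma}

\begin{proof}
The $\varphi_k$ are orthogonal on $S_R$, and $\lambda_k=\int_{S_R}|\varphi_k|^2d\mathsf g\le R^{2k+2}/(k+1)!$.

By \cite[Theorem 7]{HKPV}, $\mu_0\circ\pi_R^{-1}$ is a mixture of projection fields in which the modes $k\ge1$ are retained independently with probabilities $\lambda_k$. The $N$-particle law on $S_R$ is this mixture conditioned to retain no mode $k>N$. That event has probability $\prod_{k>N}(1-\lambda_k)\to1$, which proves (1).

Let $Q_i$ be the orthogonal projection, in the variable $z_i$, onto the closed span of $\{\varphi_k\}_{k>N}$. If $I\not\subset\{0,\dots,N\}$, then $\prod_i(1-Q_i)\Omega_I=0$. Bessel's inequality therefore gives $\varepsilon_N\le\sum_i\|Q_iG\|^2=N\|Q_1G\|^2$.

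Put $f'=f(\sum_{j\ge2}\delta_{z_j})$. Then $Q_1(f'\Omega_0)=f'Q_1\Omega_0=0$, and $f-f'$ vanishes unless $z_1\in S_R$. The operator $Q_11_{S_R}$ has squared norm $\sup_{k>N}\lambda_k$. Moreover, $N\|1_{S_R}(z_1)\Omega_0\|^2=\sum_{k=1}^N\lambda_k\le R^2$. Hence $\varepsilon_N\le4\|f\|_\infty^2R^2\sup_{k>N}\lambda_k$, and (2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:poin}}
Put $g_k=\Omega_k/\Omega_0$. Then $g_0=1$ and $E^N[g_k\bar g_l]=\delta_{kl}$. The function $g_k$ is homogeneous of degree $-k$, and $|\Omega_0|^2\mathsf g^N$ is invariant under simultaneous rotation of the $z_i$. So $E^N[g_kg_l]=0$ unless $k=l=0$. Thus $1,g_1,\bar g_1,\dots,g_N,\bar g_N$ are orthonormal for $E^N$. As $f$ is real, Bessel's inequality gives
\begin{equation}\label{half}
\sum_{k=1}^N|\langle G,\Omega_k\rangle|^2=\sum_{k=1}^N\big|E^N[f\bar g_k]\big|^2\le\frac12\Var^N(f).
\end{equation}

Let $\mathsf P$ be the orthogonal projection onto the entire functions. In the basis of complex Hermite polynomials, $\sum_i\bar\partial_i^*\bar\partial_i$ is diagonal with eigenvalues $0,1,2,\dots$, and its kernel is the range of $\mathsf P$. Since $\Omega_0$ is entire and $f$ is real,
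\[
\|G-\mathsf PG\|^2\le\sum_i\|\bar\partial_iG\|^2=\frac14E^N\sum_i|\nabla_if|^2.
\]
The function $\mathsf PG$ is antisymmetric, so \eqref{half} gives
\[
\|\mathsf PG\|^2\le(E^Nf)^2+\tfrac12\Var^N(f)+\varepsilon_N.
\]
We add these two bounds and use $\|G\|^2=E^Nf^2$. This yields
\[
\tfrac12\Var^N(f)\le\tfrac14E^N\sum_i|\nabla_if|^2+\varepsilon_N.
\]
By Lemma \ref{l:fin}, the second inequality of the theorem follows.

For the first inequality, note that $\partial\varphi_k=\sqrt k\,\varphi_{k-1}$ and $z\varphi_k=\sqrt{k+1}\,\varphi_{k+1}$. Hence
\[
\sum_i\partial_i\Omega_0=\Omega_1,\qquad\sum_iz_i\Omega_0=\sqrt{N+1}\,\Omega_J,\quad J=\{1,\dots,N-1,N+1\}.
\]
Identify $Df$ with the complex number $2\sum_i\bar\partial_if$. Since $\bar\partial_i^*=\bar z_i-\partial_i$ and $f$ is real,
\[
\frac12E^N[Df]=\sum_i\langle\bar\partial_iG,\Omega_0\rangle=\sqrt{N+1}\,\overline{\langle G,\Omega_J\rangle}-\langle G,\Omega_1\rangle.
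\]
The first term on the right tends to zero by Lemma \ref{l:fin}(2). The second has squared modulus at most $\frac12\Var^N(f)$ by \eqref{half}. Letting $N\to\infty$ completes the proof.\qed

\section{The potential of a Coulomb random point field}\label{s:4}

In Sections \ref{s:4} and \ref{s:5} we assume (A1)--(A3), and $E$ denotes expectation under $\mu$. Constants $c,C>0$ depend only on $\mu$ and may change from line to line. We write $\av{f}{A}$ for the Lebesgue average of $f$ over $A$, and we put $\bar f(a)=\av{f}{S_1(a)}$ and $\ell(x)=\log(2+|x|)$. Then
\begin{equation}\label{psibar}
|\bar\Psi(x)|\le C\ell(x),\qquad|\bar\Psi(x)-\bar\Psi(y)|\le C\ell(x-y).
\end{equation}

\subsection{Moving particles}\label{s:41}
The conditional densities \eqref{dlr} for different $R$ are compatible. So, once $\s(S_R)\ge1$, the functions $V+\sum_{x\in\pi_R\s}\Psi(\cdot-x)$ agree up to additive constants. They define a function $U$ on $\Rd$ with
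\[
\Delta U=2d\kappa-c_d\,\s.
\]
We normalize $U$ by $\bar U(0)=0$. Almost surely no particle lies on $\partial S_R$, so $V$ is bounded on $S_R$.

By \eqref{dlr}, for $k,R\in\mathbb N$ there is a measure $\nu$ on $\mathsf S$ such that, for all $G\ge0$,
\begin{equation}\label{camp}
E\sum_{\substack{x_1,\dots,x_k\in\pi_R\s\\\text{distinct}}}G\Big(\mathbf x,\s-\sum_j\delta_{x_j}\Big)=\int\nu(d\y)\int_{S_R^k}G(\mathbf x,\y)e^{-\beta H_\y(\mathbf x)}d\mathbf x.
\end{equation}
Here
\[
H_\y(\mathbf x)=\sum_j\Big\{V(x_j)+\sum_{y\in\pi_R\y}\Psi(x_j-y)\Big\}+\sum_{j<l}\Psi(x_j-x_l),
\]
and $V$ corresponds to $(\pi_R^c\y,\y(S_R)+k)$.

For $x\in\s$ and $z\in\Rd$, put
\[
U^x=U-\Psi(\cdot-x),\qquad h(x)=U^x(x),\qquad w(x,z)=e^{\beta\{h(x)-U^x(z)\}}.
\]
Let $\s^{x\to z}=\s-\delta_x+\delta_z$. This move adds $\Psi(\cdot-z)-\Psi(\cdot-x)$ to $U$, up to a constant. We apply \eqref{camp} with $k=1$ and let $R\to\infty$. This gives, for $\phi,G\ge0$,
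\begin{equation}\label{move}
E\sum_{x\in\s}\int\phi(x,z)w(x,z)G(\s^{x\to z})\,dz=E\Big[G(\s)\sum_{z\in\s}\int\phi(x,z)\,dx\Big].
\end{equation}
Superharmonicity of $U^x-\kappa|\cdot-x|^2$ gives the first inequality below, and Jensen's inequality gives the second:
\begin{align}
\av{U^x}{S_r(x)}&\le h(x)+\kappa r^2,\label{super}\\
\av{w(x,\cdot)}{S_1(a)}&\ge\exp\{\beta(h(x)-\bar U(a))-C\ell(x-a)\}.\label{jensen}
\end{align}

\subsection{A maximum principle}

\begin{lemma}\label{l:growth}
Almost surely, $\liminf_{r\to\infty}r^{-2}\av{U_+}{S_r}=0$.
\end{lemma}

\begin{proof}
In this proof $C'$ denotes an a.s.\ finite random constant, and $r\ge2$. Take $G=1$ and $\phi(x,z)=(1+|x|)^{-d-1}(1+|z|)^{-d-1}$ in \eqref{move}. Then $\sum_x\int\phi w\,dz<\infty$ a.s. By \eqref{jensen}, $h(x)\le C'\ell(x)$ for all $x\in\s$. For one fixed particle $x_0$, we also get $\av{w(x_0,\cdot)}{S_r}\le C'r$. Jensen's inequality turns this into $\av{U_-}{S_r}\le C'\log r$.

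Fix $0<\epsilon<1$ and cover $S_r$ by at most $C\epsilon^{-d}$ cubes of diameter $\epsilon r/2$. By (A1), with probability tending to one as $r\to\infty$, every cube contains a particle $x$, and so lies in $S_{\epsilon r}(x)$. By \eqref{super}, $\av{U}{S_{\epsilon r}(x)}\le\kappa\epsilon^2r^2+C'\log r$ once $\epsilon r\ge1$. Writing $U_+=U+U_-$ and summing over the cubes, we obtain
\[
\av{U_+}{S_r}\le C\epsilon^2r^2+C'\epsilon^{-d}\log r.
\]
Thus $r^{-2}\av{U_+}{S_r}\to0$ in probability, and hence a.s.\ along a subsequence.
\end{proof}

\begin{lemma}\label{l:max}
Almost surely, for each $a\in\Rd$ there are $x\in\s$ and $z\in\Rd$ with
\[
|z-x|\le1,\qquad\bar U(z)\ge\bar U(a)+\tfrac\kappa2|z-a|^2.
\]
\end{lemma}

\begin{proof}
Suppose not. Then the continuous function $v=\bar U-\bar U(a)-\frac\kappa2|\cdot-a|^2$ is negative on the closed set $\mathcal K=\bigcup_{x\in\s}\overline{S_1(x)}$. Off $\mathcal K$ it satisfies $\Delta v=d\kappa$. Hence $v_+$ is subharmonic on $\Rd$.

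By the mean value inequality and Lemma \ref{l:growth}, there is an $r$ such that $v<\frac\kappa4r^2$ on $\partial S_r(a)$. The function $v-\frac\kappa4|\cdot-a|^2$ is then subharmonic off $\mathcal K$, negative on $\mathcal K\cup\partial S_r(a)$, and zero at $a$. This contradicts the maximum principle.
\end{proof}

\subsection{Exponential moments}

\begin{proposition}\label{p:exp}
For each $K>0$ there is a constant $C_K$ such that
\[
E\,e^{K|\bar U(a)-\bar U(a')|}\le C_K(2+|a-a'|)^{C_K}\quad\text{for all }a,a'\in\Rd.
\]
\end{proposition}

\begin{proof}
Put $W=\bar U(a)-\bar U(a')$ and $L=2+|a-a'|$. We first show that, when $W$ is large, some particle gains much energy by moving. Suppose that $W\ge0$. Take $x$ and $z$ from Lemma \ref{l:max}, and put $T=W+\frac\kappa2|z-a|^2$ and $\tau=\bar U(z)-h(x)$. By \eqref{jensen},
\[
\av{w(x,\cdot)}{S_1(a')}\ge\exp\{\beta(T-\tau)-C\ell(x-a')\}.
\]
Let $u=U^x-h(x)$. Then $\av{u}{S_1(z)}\ge\tau-C$ and $S_1(z)\subset S_2(x)$, while $\av{u}{S_2(x)}\le4\kappa$ by \eqref{super}. Hence $\av{u_-}{S_2(x)}\ge2^{-d}\tau-C$. Jensen's inequality gives
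\[
1+\av{w(x,\cdot)}{S_2(x)}\ge\exp\{2^{-d}\beta\tau-C\}.
\]
Put $b=2^{-d-1}\beta$. We use the first of these two bounds if $\tau\le T/2$, and the second otherwise. We also have
\[
bT-C\ell(x-a')\ge bW+|x-a|-C\log L.
\]
With $\phi_0(x,z')=1_{S_1(a')}(z')+1_{S_2(x)}(z')$, we conclude that, on $\{W\ge0\}$,
\begin{equation}\label{gain}
e^{bW}\le CL^C\sum_{x\in\s}e^{-|x-a|}\Big\{1+\int\phi_0(x,z')w(x,z')\,dz'\Big\}.
\end{equation}

Let $G=\min\{e^{W_+},n\}$. By \eqref{psibar}, moving one particle changes $W$ by at most $C\log L$. So $G(\s)\le L^CG(\s^{x\to z'})$. Multiply \eqref{gain} by $G^K$ and apply \eqref{move}. This gives
\[
EG^{K+b}\le1+C_KL^{C_K}E[G^KZ],\qquad Z=\s(S_1(a'))+\sum_{x\in\s}e^{-|x-a|}.
\]
By (A1) and (A2), every moment of $Z$ is bounded uniformly in $a$ and $a'$. H\"older's inequality then yields
\[
EG^{K+b}\le1+C_KL^{C_K}\big(EG^{K+b}\big)^{K/(K+b)}.
\]
As $G$ is bounded, $EG^{K+b}\le C_KL^{C_K}$ with a new $C_K$ that does not depend on $n$. Let $n\to\infty$, and then interchange $a$ and $a'$.
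\end{proof}

We next split $U$ into a near part and a far part. Let $R\ge160$. Put $\Psi_R=\Psi$ for $d\ge3$ and $\Psi_R(x)=\log(12R/|x|)$ for $d=2$. Then
\begin{equation}\label{scale}
0<\Psi_R(\theta x)\le\theta^{-d}\Psi_R(x)\quad\text{for }0<\theta\le1,\ |x|\le4R.
\end{equation}
Define
\[
\Pi(z)=\sum_{y\in\pi_{2R}\s}\Psi_R(z-y),\quad A_R=\av{|\bar U|}{S_{4R}},\quad\Lambda_R=R^2+A_R,\quad h_R=\max_{x\in\pi_R\s}h(x),
\]
with $\max\emptyset=-\infty$.

\begin{lemma}\label{l:split}
\textup{(1)} $R^{2-d}\s(S_{2R})+\sup_{S_R}|U-\Pi|\le C\Lambda_R$.

\noindent\textup{(2)} If $\s(S_{R/8})=0$, then $A_R\ge cR^2$.

\noindent\textup{(3)} $Ee^{KA_R}\le C_KR^{C_K}$ for each $K>0$, and $Ee^{\beta h_R}\le CR^C$.
\end{lemma}

\begin{proof}
(1) Let $\chi\in C_0^\infty(S_4)$ be nonnegative and equal to one on $S_3$. Testing $\Delta\bar U$ against $\chi(\cdot/R)$ gives $\s(S_{2R})\le CR^d+CR^{d-2}A_R$. Hence $\av{\Pi}{S_{2R}}\le CR^{2-d}\s(S_{2R})\le C\Lambda_R$.

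The function $v=U-\Pi-\kappa|\cdot|^2$ is harmonic in $S_{2R}$, so $v=\bar v$ on $S_{2R-1}$. Thus $\sup_{S_R}|v|\le C\av{|\bar v|}{S_{3R/2}}\le C\Lambda_R$.

(2) Here $U-\kappa|\cdot|^2$ is harmonic in $S_{R/8}$. Since $\bar U(0)=0$, we get $\av{\bar U}{S_{R/16}}=\frac{d\kappa}{d+2}(R/16)^2$.

(3) The first bound follows from Jensen's inequality and Proposition \ref{p:exp}. For the second, use \eqref{jensen} with $a=0$, and then \eqref{move} with $G=1$ and $\phi=1_{S_R\times S_1}$.
\end{proof}

\section{Positivity of the self-diffusion matrix}\label{s:5}

In this section we bound $\Q_\xi$ from below by exchanging two particles. Fix orthogonal unit vectors $\xi$ and $\xi^\perp$. The existence of $\xi^\perp$ is where $d\ge2$ enters the construction. No constant below depends on these vectors.

\subsection{Selection of two particles}
For $a\in\Rd$, let
\[
\Gamma(a)=\Big\{z\in S_1(a);\ \sum_{y\in\s\cap S_2(a)}|z-y|^{1-d}\le C_1\,\s(S_2(a))\Big\}.
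\]
By Markov's inequality we can fix $C_1=C_1(d)$ so that $|\Gamma(a)|\ge|S_1|/2$. Given $\s$, choose $z\in\Gamma(0)$ and $z'\in\Gamma(8\xi)$ independently and uniformly. Let $x$ and $x'$ be the particles of $\s$ nearest to $z$ and $z'$. They are a.s.\ unique. From now on, $E$ also averages over auxiliary choices.

Let $\mathcal R$ be the least $R\in\{160\cdot2^j;j\ge0\}$ with $\s(S_{R/4})\ge1$. On $\{\mathcal R=R\}$ we have $x,x'\in S_R$. If moreover $R>160$, then $\s(S_{R/8})=0$. So Lemma \ref{l:split}(2) and (3) give, for every $K>0$,
\begin{equation}\label{hole}
E[e^{K\Lambda_R};\mathcal R=R]\le C_Ke^{-2R^2}Ee^{C_KA_R}\le C_KR^{C_K}e^{-2R^2}.
\end{equation}
In particular, $x$ and $x'$ are integrable.

\begin{lemma}\label{l:seg}
On $\{\mathcal R=R\}$ there are sets $\Gamma_\pm\subset S_1(4\xi\pm4\xi^\perp)$, depending measurably on $(\s,z,z')$ and of measure at least $|S_1|/2$, with the following property. For $v\in\Gamma_+\cup\Gamma_-$, we have $\Pi\le C\Lambda_R$ on the segments $[z,v]$ and $[z',v]$.
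\end{lemma}

\begin{proof}
All these segments lie in $S_9$. If $R>160$, they are at distance at least $R/16$ from $\s$. Then $\Pi\le CR^{2-d}\s(S_{2R})\le C\Lambda_R$ on them, and we take the full balls.

Let $R=160$. The definition of $\Gamma(a)$ gives $\Pi(z)+\Pi(z')\le C\s(S_{2R})\le C\Lambda_R$. Let $\theta$ be the angle between $v-z$ and $y-z$. The segment $[z,v]$ is at distance at least $|z-y|\sin\theta$ from $y$. On this segment, therefore, $\Psi_R(\cdot-y)$ is at most $\Psi_R(z-y)$ times
\[
(\sin\theta)^{2-d}\quad(d\ge3),\qquad1-\log\sin\theta\quad(d=2).
\]
These factors are integrable on the unit sphere. If $v$ is uniform in $S_1(4\xi\pm4\xi^\perp)$, the direction of $v-z$ has a bounded density. So the mean of $\sup_{[z,v]}\Pi$ over $v$ is at most $C\Pi(z)$. The same holds for $z'$, and Markov's inequality completes the proof.
\end{proof}

\subsection{The exchange path}
Choose $v\in\Gamma_+$ and $v'\in\Gamma_-$ independently and uniformly. We work on the event $\mathsf E_R=\{\mathcal R=R,\ x\ne x'\}$ and put $\y=\s-\delta_x-\delta_{x'}$. Let $\gamma:[0,4]\to S_R^2$ be the piecewise affine path that visits
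\[
(x,x'),\quad(z,z'),\quad(v,v'),\quad(z',z),\quad(x',x)
\]
at times $0,1,2,3,4$. Let $H_\y$ be as in \eqref{camp} with $k=2$.

\begin{lemma}\label{l:barrier}
On $\mathsf E_R$, for all $0\le t\le4$,
\[
H_\y(\gamma_t)-H_\y(\gamma_0)\le\Xi_R:=\tfrac14h_R+C\Lambda_R.
\]
Moreover, $E[\s(S_R)e^{\beta\Xi_R};\mathsf E_R]\le CR^Ce^{-R^2}$.
\end{lemma}

\begin{proof}
Define the nonnegative function
\[
\mathcal H(y_1,y_2)=\Psi_R(y_1-y_2)+\sum_{y\in\pi_{2R}\y}\{\Psi_R(y_1-y)+\Psi_R(y_2-y)\}.
\]
By Lemma \ref{l:split}(1), the oscillation of $H_\y-\mathcal H$ on $S_R^2$ is at most $C\Lambda_R$. The same lemma gives
\[
\mathcal H(\gamma_0)\le h(x)+h(x')+C\Lambda_R\le2h_R+C\Lambda_R.
\]
So it is enough to prove
\begin{equation}\label{98}
\mathcal H(\gamma_t)\le\tfrac98\mathcal H(\gamma_0)+C\Lambda_R.
\end{equation}

For $1\le t\le3$, the two components of $\gamma_t$ are at distance at least $8/\sqrt2-2>3$ from each other. Hence $\mathcal H(\gamma_t)\le C\Lambda_R$ by Lemma \ref{l:seg}.

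For $0\le t\le1$, write $\gamma_t=(x_t,x'_t)$. Let $y\in\y$. Since $|z-y|\ge|z-x|$, the triangle inequality gives $|x_t-y|\ge t|z-y|$. Also,
\[
|x_t-y|^2=(1-t)|x-y|^2+t|z-y|^2-t(1-t)|z-x|^2\ge(1-t)^2|x-y|^2.
\]
The same bounds hold for $x'_t$. Adding $|z-x|^2\le|z-x'|^2$ and $|z'-x'|^2\le|z'-x|^2$ gives $(x-x',z-z')\ge0$. Therefore
\[
|x_t-x'_t|\ge\max\{(1-t)|x-x'|,\ t|z-z'|\}.
\]
Since $\Psi_R$ is radially decreasing, \eqref{scale} now yields
\[
\mathcal H(\gamma_t)\le\min\{(1-t)^{-d}\mathcal H(\gamma_0),\ t^{-d}\mathcal H(\gamma_1)\}.
\]
We use the first term while $(1-t)^{-d}\le9/8$, and the second afterwards. This proves \eqref{98} on $[0,1]$. The interval $[3,4]$ follows from the symmetry of $\mathcal H$.

Finally, $\s(S_R)\le CR^de^{\Lambda_R}$ by Lemma \ref{l:split}(1). The moment bound follows from the Cauchy--Schwarz inequality, Lemma \ref{l:split}(3) and \eqref{hole}.
\end{proof}

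\subsection{The lower bound}
For $f\in\DY_\circ$, put
\begin{equation}\label{F}
F_\y(y_1,y_2)=(\xi,y_1)+f\big(\vartheta_{y_1}(\y+\delta_{y_2})\big).
\end{equation}
The gradient of $F_\y$ in $y_1$ is $\xi-Df$, and its gradient in $y_2$ is one of the $\nabla_if$. Hence \eqref{camp} and \eqref{palm} give
\begin{equation}\label{energy}
\int\frac{\nu(d\y)}{\y(S_R)+2}\int_{S_R^2}|\nabla F_\y|^2e^{-\beta H_\y}d\mathbf x\le\rho\,|S_R|\,\Q_\xi(f).
\end{equation}

\begin{proposition}\label{p:pos}
There is a $c>0$ such that $\Q_\xi(f)\ge c$ for all unit vectors $\xi$ and all bounded $f\in\DY_\circ$.
\end{proposition}

\begin{proof}
For $y\in\s$, let $u(y)=(\xi,y)+f(\vartheta_y(\s-\delta_y))$. The selection rule commutes with translations, so $(x'-8\xi,\vartheta_{8\xi}\s)$ has the same law as $(x,\s)$. Hence
\begin{equation}\label{eight}
E[u(x')-u(x)]=8.
\end{equation}
On $\mathsf E_R$ we have $u(x)=F_\y(\gamma_0)$, $u(x')=F_\y(\gamma_4)$ and $|\dot\gamma_t|\le CR$. By Lemma \ref{l:barrier} and the Cauchy--Schwarz inequality,
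\begin{equation}\label{CS}
E[|u(x')-u(x)|;\mathsf E_R]\le CR\,\big(CR^Ce^{-R^2}\big)^{1/2}I_R^{1/2},
\end{equation}
where
\[
I_R=E\Big[\frac1{\s(S_R)}\int_0^4|\nabla F_\y|^2(\gamma_t)\,e^{-\beta\{H_\y(\gamma_t)-H_\y(\gamma_0)\}}dt\,;\ \mathsf E_R\Big].
\]

Given $\s$, the vector $(z,z',v,v')$ has a density bounded by $16|S_1|^{-4}$ and supported in $S_R^4$. We replace that density by this bound. We also replace the selected pair $(x,x')$ by the sum over all ordered pairs of distinct particles in $S_R$. Then \eqref{camp} cancels the factor $e^{\beta H_\y(\gamma_0)}$, and
\[
I_R\le C\int\frac{\nu(d\y)}{\y(S_R)+2}\int_0^4dt\int_{(S_R^2)^3}\big(|\nabla F_\y|^2e^{-\beta H_\y}\big)(\gamma_t)\,d\mathbf x\,d\mathbf z\,d\mathbf v,
\]
with $\mathbf x=(x,x')$, $\mathbf z=(z,z')$ and $\mathbf v=(v,v')$.

For fixed $t$, the point $\gamma_t$ is a convex combination of two of these three variables, possibly with their components interchanged. One of the two coefficients is at least $1/2$. Changing the corresponding variable to $\gamma_t\in S_R^2$ costs a Jacobian factor of at most $2^{2d}$. The other two variables contribute $|S_R|^4$. So \eqref{energy} gives $I_R\le CR^{5d}\Q_\xi(f)$.

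The difference $u(x')-u(x)$ vanishes when $x=x'$. Summing \eqref{CS} over $R=160\cdot2^j$ and using \eqref{eight}, we obtain $8\le C\Q_\xi(f)^{1/2}$.
\end{proof}

\section{Proof of the main theorems}\label{s:6}

\subsection{Proof of Theorem \ref{t:gin}}
By rotation invariance, $2\alpha=\sigma^2I$ for some $\sigma\ge0$. Let $|\xi|=1$, $f\in\DY_\circ$ and $\mathbf m=\int Df\,d\mu_0$. Theorem \ref{t:poin} gives
\[
\Q_\xi(f)\ge|\xi-\mathbf m|^2+|\mathbf m|^2\ge\tfrac12.
\]
Thus $\sigma^2\ge1/2$.

For the upper bound, take $\xi=(1,0)$ and $f=a\sum_i\phi(s_i)$, where $\phi(y)=-y_1e^{-|y|^2/2}$ and $a\in\mathbb R$. We approximate $\phi$ by smooth cut-offs. The intensity of $\mu_0$ is $\rho_0(y)=\pi^{-1}(1-e^{-|y|^2})$, and
\[
\int\nabla\phi\,\rho_0\,dy=\frac49\,\xi,\qquad
\int|\nabla\phi|^2\rho_0\,dy=\int_0^\infty\Big(1-r+\frac{r^2}2\Big)(e^{-r}-e^{-2r})\,dr=\frac58.
\]
A determinantal field with a Hermitian kernel satisfies $\Var(\sum_ig(s_i))\le\int g^2\rho_0\,dy$. Hence
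\[
\sigma^2\le\min_a\Big\{\Big(1-\frac49a\Big)^2+\frac54a^2\Big\}=\frac{405}{469}.
\]

Theorem \ref{t:poin} implies $\Var_{\mu_0}(f)\le\EY(f,f)$ on $\DY$. So $\Y$ is ergodic, and the functions of mean zero in $\DY$ form a Hilbert space under $\EY$. By the Riesz theorem, \eqref{cell} with $\lambda=0$ has a solution $\psi$ of mean zero, which is linear in $\xi$. It minimizes $\Q_\xi$, and for $|\xi|=1$ we have
\[
\sigma^2=\Q_\xi(\psi)=1-2\EY(\psi,\psi).
\]
Lemma \ref{l:mart} gives
\begin{equation}\label{dec}
(\xi,X_t-X_0)=M_t-\psi(\Y_t)+\psi(\Y_0).
\end{equation}

By the ergodic theorem, $\langle M\rangle_t/t\to\sigma^2$ a.s. By \eqref{LZ}, stationarity and the Borel--Cantelli lemma, $\sup_{u\le t}|\psi(\Y_u)|/\sqrt t\to0$ a.s. By Fubini's theorem, both limits hold almost surely from $dx\times\mu_0$-a.e.\ starting point, simultaneously for a countable dense set of directions $\xi$.

For such a starting point, apply the functional central limit theorem and the law of the iterated logarithm for continuous martingales to \eqref{dec}. This gives both assertions of (1) for $X$. By \eqref{palm}, for $\mug$-a.s.\ $\s$, the point $(x,\vartheta_x(\s-\delta_x))$ is such a starting point for every $x\in\s$. This proves (1).

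For (2), the martingale property gives $E_{\mu_0}[M_t\psi(\Y_0)]=0$. The diffusion $(X,\Y)$ is symmetric with respect to $dx\times\mu_0$ and commutes with translations of $X$. So $(X_t-X_0,\Y_0,\Y_t)$ and $(X_0-X_t,\Y_t,\Y_0)$ have the same law. This reversal changes the sign of $M_t$, and therefore $E_{\mu_0}[M_t\psi(\Y_t)]=0$ as well. Hence
\[
E_{\mu_0}(\xi,X_t-X_0)^2=\sigma^2t+E_{\mu_0}\big(\psi(\Y_t)-\psi(\Y_0)\big)^2.
\]
By the spectral theorem, the last term is at most
\[
\min\{2\Var_{\mu_0}(\psi),\ 2t\,\EY(\psi,\psi)\}\le(1-\sigma^2)\min\{1,t\}.
\]
Summing over two orthogonal directions proves (2).\qed

\subsection{Proof of Theorem \ref{t:coul}}
Assertion (1) follows from \eqref{var} and Proposition \ref{p:pos}. For (2), we verify the hypothesis of Lemma \ref{l:KV}.

Let $f\in\DY$ satisfy $\EY(f,f)=0$. Take $f_n\in\DY_\circ$ with $f_n\to f$ in $L^2(\mu_0)$ and $\Q_0(f_n)\to0$. Define $F_{n,\y}$ and $F_\y$ by \eqref{F} with $\xi=0$, and fix $R\in\mathbb N$. By \eqref{energy} and its analogue without gradients, there is a subsequence along which $F_{n,\y}\to F_\y$ and $\nabla F_{n,\y}\to0$ in $L^2(S_R^2,e^{-\beta H_\y}d\mathbf x)$ for $\nu$-a.e.\ $\y$.

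The weight $e^{-\beta H_\y}$ is positive and continuous on the open set
\[
\{(y_1,y_2)\in S_R^2;\ y_1\ne y_2,\ y_1\notin\y,\ y_2\notin\y\}.
\]
This set is connected because $d\ge2$. So $F_\y$ is a.e.\ constant on $S_R^2$, and in particular it is symmetric.

As $R$ is arbitrary, $f(\vartheta_x(\s-\delta_x))$ a.s.\ takes the same value at all $x\in\s$. That value is a translation invariant function of $\s$, so it is constant by ergodicity. By \eqref{palm}, $f$ is constant $\mu_0$-a.s.\qed

\section{Appendix: proof of Proposition \ref{p:lim}}\label{s:7}

Let $U_N=\Phi^N+\sum_{x\in\s_N}\Psi(\cdot-x)$, normalized by $\bar U_N(0)=0$. We first show that $U_N$ is tight in $L^1_{\mathrm{loc}}(\Rd)$.

Let $r$ be large. By (A1), $\s_N$ has a particle $x\in S_r$ with probability close to one for large $N$. Put $m=\s_N(S_{4r})$, which is tight and is unchanged by moves inside $S_{4r}$. The identity \eqref{move} holds for $\s_N$ and gives
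\[
E\Big[\frac1{m\vee1}\sum_{y\in\pi_{4r}\s_N}\av{w(y,\cdot)}{S_{4r}}\Big]\le1.
\]
So $\int_{S_{4r}}(U_N^x-h(x))_-$ is tight. Since $\Delta U_N^x\le C$ on $S_{4r}$ for large $N$, we also have $\av{U_N^x-h(x)}{S_{3r}(x)}\le Cr^2$. Hence $\|U_N\|_{L^1(S_{2r})}$ is tight. The total variation of $\Delta U_N$ on $S_{2r}$ is tight too. Elliptic compactness now gives the tightness of $U_N$.

Pass to a subsequence along which $(\s_N,U_N)$ converges in law, and realize the convergence a.s. The limit $(\s,U)$ satisfies $\s\sim\mu$ and $\Delta U=2d\kappa-c_d\s$. Fix $R\in\mathbb N$ and put $V=U-\sum_{x\in\pi_R\s}\Psi(\cdot-x)$, regarded modulo constants. Define $V_N$ in the same way.

Almost surely $\s(\partial S_R)=0$, so $V_N\to V$ uniformly on $\overline{S_R}$. The probability measure \eqref{dlr} depends continuously on $V$ in the uniform norm. Therefore the points of $\s$ in $S_R$ have the density \eqref{dlr} conditionally on $(\pi_R^c\s,\s(S_R),V|_{S_R})$.

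It remains to show that $V$ is a function of $(\pi_R^c\s,\s(S_R))$. The conditional law just obtained gives \eqref{move} for the pair $(\s,U)$, with $G$ allowed to depend on differences $\bar U(a)-\bar U(a')$. The proof of Proposition \ref{p:exp} uses only this identity, the equation for $\Delta U$, (A1) and (A2). Hence $E|\bar U(a)|\le C\ell(a)$.

Let $V$ and $V'$ be conditionally independent copies given $(\pi_R^c\s,\s(S_R))$. Then $V-V'$ is harmonic on $\Rd$. By the last bound and \eqref{psibar}, $E\av{|V-V'|}{S_r}=O(\log r)$ for a suitable choice of the constants. The gradient estimate for harmonic functions shows that $V-V'$ is a.s.\ constant. Thus $V$ is determined by $(\pi_R^c\s,\s(S_R))$ up to a constant, which is (A3).\qed

\end{document}
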